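\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[top=3.2cm,bottom=3cm,left=2.7cm,right=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\renewcommand{\H}{\mathcal H}
\newcommand{\m}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

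\title[Uniform Convergence of Potts Interfaces]{Density Estimates and Uniform Convergence of Interfaces in the Ising and Potts Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study interfaces created by boundary conditions in the Ising and Potts models in dimension $d\geq 3$. Cerf and Pisztora showed that the phases converge in $L^1$ to a minimal partition. We prove that, in the interior of the domain, the interfaces converge in the Hausdorff sense and the local magnetisation converges uniformly away from the limiting surface.

The proof rests on two estimates which hold for every boundary condition. A Fortuin--Kasteleyn cluster which does not reach the boundary is small, and a cluster which connects the centre of a cube to its exterior fills a fixed fraction of the cube. As an application, we show that a Gibbs state which has the colour density of a pure phase is that pure phase, without assuming any translation invariance.

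For the Ising model, the results hold at all subcritical temperatures. For the Potts model, they hold below the slab threshold, some of them with at most countably many exceptional temperatures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

On large scales, the boundaries between coexisting phases are expected to behave like soap films. The standard microscopic setting for this question is the $q$-state Potts model, which for $q=2$ is the Ising model. Let $\Lambda\subset\Z^d$ be finite, let $\partial\Lambda$ be its outer vertex boundary and let $\E(\Lambda)$ be the set of edges with at least one endpoint in $\Lambda$. Given a boundary condition $\eta\in\{1,\dots,q\}^{\partial\Lambda}$, a colouring $\sigma$ of $\Lambda\cup\partial\Lambda$ which extends $\eta$ has probability proportional to
\[
\exp\big(-\beta\,\#\{xy\in\E(\Lambda):\sigma_x\neq\sigma_y\}\big).
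\]

In dimension $d\geq3$, the macroscopic theory is due to Bodineau \cite{Bod99} and to Cerf and Pisztora \cite{CP00,CP01}. In particular, suppose that different colours are prescribed on different parts of the boundary of a domain of size $N$. It is shown in \cite{CP01} that the rescaled regions occupied by the phases are close in $L^1$ to a partition of least surface energy.

Such a statement does not see sets of small volume. It leaves open whether the interface itself is close to the minimal surface, or whether it sends filaments deep into the phases. A filament of length $N$ costs an energy of order $N$, while the large deviation estimates have errors $o(N^{d-1})$. Bodineau, Ioffe and Velenik \cite{BIV}, discussing the Wulff problem, note that the variational problem is not stable in Hausdorff distance when $d\geq 3$, and suggest that the microscopic models may be more stable than the variational problem. Uniform control of interfaces is available in two classical situations:
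\begin{enumerate}
\item in the plane, where interfaces are curves, see \cite{DKS,BIV,CDIV};
\item for flat interfaces parallel to a coordinate plane at very low temperature, see \cite{Dob,GG,GL,CL}.
\end{enumerate}
We obtain such control for $d\geq3$, for arbitrary boundary conditions, and in the whole temperature range of \cite{CP01}.

We work with the Edwards--Sokal coupling \cite{ES}. Put $p=1-e^{-\beta}$. A \emph{configuration} is a pair $(\sigma,\omega)$, where $\sigma$ is as above, $\omega$ declares every edge of $\E(\Lambda)$ open or closed, and open edges join vertices of equal colour. The measure $\P^\eta_\Lambda$ gives it a probability proportional to the weight
\[
p^{\#\text{open edges}}\,(1-p)^{\#\text{closed edges}}.
\]
Its $\sigma$-marginal is the Potts model. The components of $\Lambda\cup\partial\Lambda$ formed by the open edges are called \emph{clusters}, and $C_x$ is the cluster of $x$. A cluster \emph{floats} if it is contained in $\Lambda$. Distances refer to the maximum norm $\|\cdot\|$, and we write
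\[
\Lambda_r(x)=\{y\in\Z^d:\|y-x\|\leq r\},\qquad \Phi(S)=\max\big\{\diam S,\ |S|^{(d-1)/d}\big\}.
\]

Let $\theta^0\leq\theta^1$ be the percolation probabilities of the free and wired random-cluster measures $\phi^0,\phi^1$ on $\Z^d$ with parameters $p,q$. We use the two hypotheses of \cite{CP01}.
\begin{enumerate}[label=(H\arabic*)]
\item $d\geq3$, $q\geq 2$ is an integer and $\beta>\hat\beta_c$, where $\hat\beta_c<\infty$ is the slab threshold of \cite{Pis}.
\item $\theta^0=\theta^1$. The common value is denoted by $\theta$.
\end{enumerate}
Hypothesis (H1) is assumed throughout, and (H2) only where stated. For $q=2$, both hold for every $\beta>\beta_c$ \cite{Bod05,Bod06}. In general, (H2) is equivalent to $\phi^0=\phi^1$ and fails for at most countably many $\beta$ \cite[Theorems 4.63 and 5.16]{Gri}. Under (H2), the vector of colour frequencies in the pure phase $\mu^i$ is
\[
\m_i=\frac{1-\theta}{q}\,(1,\dots,1)+\theta\,e_i\in\R^q .
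\]

For the scaling limit, let $\Omega\subset\R^d$ be bounded and open. Let $\Lambda_N\subset \Z^d$ have $O(N^d)$ points and contain $NK\cap\Z^d$ for every compact $K\subset\Omega$ once $N$ is large. We sample configurations in the sets $\Lambda_N$ on a common probability space, with arbitrary and possibly random boundary conditions. Fix integers $f=f(N)$ with
\begin{equation}\label{eq scale}
f^{d-1}/\log N\to\infty,\qquad f/N\to0 .
\end{equation}
For $y\in\Omega$, let $\rho_N(y)\in\R^q$ be the vector of colour frequencies in $\Lambda_f(\lfloor Ny\rfloor)$, or $0$ if this cube is not contained in $\Lambda_N$. Let $\K_N^j$ be the set of vertices of $\Lambda_N$ which are connected to a boundary vertex of colour $j$.

Given a measurable partition $E=(E_1,\dots,E_q)$ of $\Omega$, let $F_j$ be the support in $\Omega$ of the measure $\one_{E_j}\,dy$, and put
\[
\m_E=\sum_j \m_j\one_{E_j},\qquad \Sigma=\bigcup_{i\neq j}F_i\cap F_j .
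\]
We say that $X_N\to X$ \emph{in the Hausdorff sense in $\Omega$} if $\dist(y,X_N)\to0$ for all $y\in X$, and every point of $\Omega\setminus X$ has a neighbourhood which meets only finitely many $X_N$. For subsets of $\Omega$, this means that $X_N\cup\partial\Omega\to X\cup\partial\Omega$ in Hausdorff distance.

\begin{maintheorem}
Assume \emph{(H1)}. There are constants $C,c,c_*>0$, depending only on $d,q,\beta$, with the following properties.
\begin{enumerate}
\item For every finite $\Lambda$, every $\eta$, every $x\in\Lambda$ and every $t\geq0$,
\[
\P^\eta_\Lambda\big(C_x\text{ floats},\ \Phi(C_x)\geq t\big)\leq Ce^{-ct}.
\]
\item For every finite $\Lambda\supset\Lambda_r(x)$ and every $\eta$,
\[
\P^\eta_\Lambda\big(C_x\not\subset\Lambda_r(x),\ |C_x\cap\Lambda_r(x)|<c_*|\Lambda_r(x)|\big)\leq Ce^{-cr}.
\]
\item In the Edwards--Sokal coupling of any Gibbs state on $\Z^d$, almost surely every infinite cluster has lower density at least $c_*$. In particular, there are at most $1/c_*$ infinite clusters.
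\end{enumerate}
If \emph{(H2)} holds as well, then so do the following statements.
\begin{enumerate}\setcounter{enumi}{3}
\item Almost surely, whenever $\rho_N$ converges weakly to some $\m_E$ along a subsequence, we have $N^{-1}\K^j_N\to F_j$ in the Hausdorff sense in $\Omega$ for every $j$.
\item Along the same subsequence, $\rho_N\to\m_i$ locally uniformly on $F_i\setminus\Sigma$ for every $i$, and for $0<\eps<\theta/2$ the transition layers
\[
I_N^\eps=\{y\in\Omega:\|\rho_N(y)-\m_i\|\geq\eps\text{ for all }i\}
\]
converge to $\Sigma$ in the Hausdorff sense in $\Omega$.
\item Every Gibbs state $\mu$ and every colour $i$ satisfy
\[
c_*\,\|\mu-\mu^i\|_{\mathrm{TV}}\leq \mu^i(\sigma_0=i)-\limsup_{r\to\infty}\frac1{|\Lambda_r(0)|}\sum_{x\in\Lambda_r(0)}\mu(\sigma_x=i).
\]
\end{enumerate}
\end{maintheorem}

These statements are proved in Theorems \ref{thm floating}, \ref{thm density}, \ref{thm hausdorff} and \ref{thm gibbs}. Together with \cite{CP01}, they give the convergence of Potts interfaces to soap films in Corollary \ref{cor films}. The convergence results concern the interior of $\Omega$, and we do not treat volume constraints.

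For Bernoulli percolation, the bounds in (1) are due to Chayes, Chayes and Newman \cite{CCN} and to Kesten and Zhang \cite{KZ}. In the bulk of a pure phase they follow from the coarse graining of Pisztora \cite{Pis}. The difficulty is the uniformity in $\eta$. A boundary condition with several colours conditions the random-cluster measure on a disconnection event whose probability can be exponentially small in $|\partial\Lambda|$. The blocks along an interface are then bad in the usual coarse graining, which therefore says nothing about a cluster running along the interface.

We use a notion of regular block which allows interfaces, and which only forbids certain disconnections between clusters of the \emph{same} colour. Blocks are regular with high probability under every boundary condition. A floating cluster can be recoloured at no cost, and we show that one of the $q$ choices makes a fixed fraction of the blocks around it irregular. This is a probabilistic counterpart of merging a small chamber of a minimal partition with one of its neighbours, as in \cite{Leo}. Statement (2) follows from (1) by De Giorgi's differential inequality for minimal boundaries. The passage from density estimates to uniform convergence follows Caffarelli and C\'ordoba \cite{CC}.

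Section \ref{sec aux} contains the known results which we use and their first consequences. Floating clusters are treated in Section \ref{sec floating}, the density estimate in Section \ref{sec density} and the scaling limit in Section \ref{sec hausdorff}. Section \ref{sec applications} gives applications to soap films, wetting and Gibbs states. The examples in Section \ref{sec examples} show that the rates in (1) and (2) and the scale $(\log N)^{1/(d-1)}$ in \eqref{eq scale} are optimal.

\section{Proofs}

\subsection{Auxiliary Estimates}\label{sec aux}

The following properties of $\P=\P^\eta_\Lambda$ are immediate from the form of the weights.
\begin{itemize}
\item[(M)] Let $\Delta_1,\dots,\Delta_n\subset\Lambda$ be disjoint, with no edge joining two of them. Given the colours outside $\bigcup\Delta_j$ and the edges outside $\bigcup\E(\Delta_j)$, the configurations in the sets $\Delta_j$ are independent with laws $\P^\sigma_{\Delta_j}$.
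\item[(B)] Given $\sigma$, the edges are independent, and each is closed with probability at least $e^{-\beta}$.
\item[(R)] Given $\omega$, the colours of the floating clusters are independent and uniform.
\item[(F)] Every configuration has probability at least $q^{-|\Lambda|}\min\{p,1-p\}^{2d|\Lambda|}$.
\end{itemize}
Recolouring a floating cluster preserves the weight. Suppose that in every configuration of an event $\A$, the cluster $C_x$ floats and can be recoloured so that an event $\A'$ occurs. The resulting map is at most $q$-to-one, and so
\begin{equation}\label{eq recolour}
\P(\A)\leq q\,\P(\A').
\end{equation}

A \emph{cube of side $s$} is a translate $\Delta$ of $\{0,\dots,s-1\}^d$. We write $\omega|_\Delta$ for the restriction of $\omega$ to the edges with both endpoints in $\Delta$, and call its components \emph{$\Delta$-clusters}. For a partition $\xi$ of the inner vertex boundary of $\Delta$, let $\phi^\xi_\Delta$ be the random-cluster measure on these edges in which the classes of $\xi$ are wired. Under (H1) we have $\theta^0>0$, and we put $\vartheta=\theta^0/2$.

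\begin{definition}
Let $0<\delta<\vartheta$. A cube $\Delta$ of side $s$ is \emph{$\delta$-pure} if there is a $\Delta$-cluster $D(\Delta)$ with
\[
(\theta^0-\delta)s^d\leq|D(\Delta)|\leq(\theta^1+\delta)s^d,
\]
and the other $\Delta$-clusters of diameter at least $s^{1/d}$ have at most $\delta s^d$ vertices in total.
\end{definition}

In a $\delta$-pure cube, $|D(\Delta)|\geq\vartheta s^d$. If $s$ is large, then $D(\Delta)$ is unique, and
\begin{equation}\label{eq others}
\#\{x\in\Delta\setminus D(\Delta):\diam C_x\geq s^{1/d}\}\leq2\delta s^d .
\end{equation}
Indeed, such a vertex either lies within distance $s^{1/d}$ of the inner boundary of $\Delta$, or belongs to a $\Delta$-cluster of diameter at least $s^{1/d}$.

The next theorem is our only input on the supercritical phase. Pisztora proves it in a stronger form, with a constant depending on $\delta$ in place of $s^{1/d}$.

\begin{theorem}[{\cite[Theorem 1.2]{Pis}}]\label{thm pisztora}
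For every $\delta\in(0,\vartheta)$ there is $c_\delta>0$ such that every cube $\Delta$ of sufficiently large side $s$ satisfies
\[
\sup_\xi\phi^\xi_\Delta(\Delta\text{ is not $\delta$-pure})\leq\exp(-c_\delta s^{d-1}).
\]
\end{theorem}

To transfer this to $\P^\eta_\Lambda$, we cut off all boundary colours but one. For a cube $\Delta\subset\Lambda$ and a colour $i$, let $N_i(\Delta)$ be the number of vertices of $\partial\Delta$ whose cluster meets $\partial\Lambda$ and has a colour different from $i$.

\begin{lemma}\label{lem transfer}
Let $\Delta\subset\Lambda$ be a cube of side $s$, and let $\A$ depend only on $\omega|_\Delta$. For every $a\geq0$,
\begin{equation}\label{eq transfer}
\P^\eta_\Lambda\big(\A,\ N_i(\Delta)\leq a\big)\leq e^{\beta a}\sup_\xi\phi^\xi_\Delta(\A).
\end{equation}
If $\Delta_1,\dots,\Delta_l\subset\Delta$ are disjoint cubes of side at least $k$, and $k$ is large in terms of $\delta$, then
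\begin{equation}\label{eq many}
\P^\eta_\Lambda(\text{no $\Delta_j$ is $\delta$-pure})\leq\exp\big(2d\beta s^{d-1}-c_\delta\,l\,k^{d-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Consider the vertices of $\partial\Delta$ which are connected, without using $\E(\Delta)$, to a vertex of $\partial\Lambda$ of colour different from $i$. Let $G$ be the set of edges joining them to $\Delta$. Then $|G|\leq N_i(\Delta)$. Neither $G$ nor $\A$ depends on the edges between $\Delta$ and $\partial\Delta$, so (B) gives
\[
\P(\A,\ |G|\leq a)\leq e^{\beta a}\,\P(\A,\ G\text{ is closed}).
\]
The law of $\omega$ is the random-cluster measure with $\partial\Lambda$ wired, conditioned on the absence of open paths between boundary vertices of different colours. Condition on all edges other than those of $\omega|_\Delta$, and suppose that $G$ is closed. No open path from a boundary vertex of colour different from $i$ can enter $\Delta$. The constraint therefore does not involve $\omega|_\Delta$, whose conditional law is some $\phi^\xi_\Delta$. This proves \eqref{eq transfer}.

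For \eqref{eq many}, take $a=|\partial\Delta|=2ds^{d-1}$. By the domain Markov property of $\phi^\xi_\Delta$, Theorem \ref{thm pisztora} can be applied to the cubes $\Delta_j$ one after another.
\end{proof}

The last auxiliary lemma finds a cube of definite size in which only two phases are visible. Here $|\cdot|$ is Lebesgue measure.

\begin{lemma}\label{lem window}
For all $M',a,\delta>0$ there is $\varrho\in(0,1)$ with the following property. Let $E_0,\dots,E_q$ be a partition of $(0,1)^d$ whose relative perimeters have sum at most $M'$, and let $a\leq|E_0|\leq1-a$. Then there are $i\neq0$ and an axis-parallel cube $R\subset(0,1)^d$ of side at least $\varrho$ with
\[
|E_0\cap R|\geq(\tfrac12-\delta)|R|,\qquad |E_i\cap R|\geq(\tfrac12-\delta)|R|.
\]
\end{lemma}

\begin{proof}
Suppose that there are counterexamples for $\varrho=1/2,1/3,\dots$. By compactness in $BV$, a subsequence converges in $L^1$ to a partition of finite perimeter with $a\leq|E_0|\leq1-a$. The reduced boundary $\partial^*E_0$ has positive $\H^{d-1}$-measure in $(0,1)^d$ by the relative isoperimetric inequality. Almost every point of it lies in $\partial^*E_i$ for some $i\neq0$ \cite[Theorem 4.17]{AFP}. At such a point both sets blow up to half-spaces, so each fills more than the fraction $\frac12-\delta$ of a small cube centred there. The same is then true far along the subsequence, a contradiction.
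\end{proof}

\subsection{Floating Clusters}\label{sec floating}

An \emph{$s$-cell} is a cube $sz+\{0,\dots,s-1\}^d$ with $z\in\Z^d$. For an $s$-cell $X$, we denote the concentric cube of side $3s$ by $X^+$.

We first show that a cluster is unlikely to pass many dense pieces of its own colour without joining one of them. The exploration by shells is modelled on \cite{CCN}.

Fix integers $m,n,J\geq1$, put $h=(n+2)m$, and suppose that $\Lambda_{Jh}(x)\subset\Lambda$. An \emph{anchor} in a set $Z$ is an $X$-cluster with at least $\vartheta m^d$ vertices, where $X\subset Z$ is an $m$-cell. Let $0\leq j<J$. If $x$ is connected within $\Lambda_{jh}(x)$ to a vertex at distance $jh$ from $x$, let $y_j$ be the first such vertex in lexicographic order. Let $\nu_j$ be the first signed coordinate vector with $\langle y_j-x,\nu_j\rangle=jh$, and put
\[
Z_j=\{z\in\Z^d:\langle z-y_j,\nu_j\rangle\geq1,\ \|z-y_j\|\leq h-1\}\subset\Lambda_{(j+1)h}(x)\setminus\Lambda_{jh}(x).
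\]
This box contains a cube made of $n^d$ $m$-cells. If there is no such vertex, put $Z_j=\emptyset$. Define the events
\begin{align*}
\mathcal O_j&=\{Z_j\text{ contains an anchor of colour }\sigma_x\},\\
\mathcal S_j&=\{Z_j\text{ contains an anchor connected to $x$ within }\Lambda_{(j+1)h}(x)\}.
\end{align*}
Let $\mathcal T_x$ be the event that at least $J/q$ of the events $\mathcal O_j$ occur, but none of the events $\mathcal S_j$.

\begin{lemma}\label{lem thread}
There is $A=A(d,q,\beta)>0$ such that $\P^\eta_\Lambda(\mathcal T_x)\leq(1+e^{-Ah})^{-J/q}$.
\end{lemma}

\begin{proof}
Let $\F_j$ be generated by the colours in $\Lambda_{jh}(x)$ and by $\omega|_{\Lambda_{jh}(x)}$. Then $Z_j$ is $\F_j$-measurable and $\mathcal O_j,\mathcal S_j\in\F_{j+1}$.

Take a configuration in $\mathcal O_j$ and an anchor $D$ in $Z_j$ of colour $\sigma_x$. There is a self-avoiding lattice path $y_j=v_0,v_1,\dots,v_l$ with $l\leq dh$ and $v_1,\dots,v_l\in Z_j$, of which only $v_l$ lies in $D$. Give the vertices $v_1,\dots,v_{l-1}$ the colour $\sigma_x$, open the edges of the path, and close all other edges at $v_1,\dots,v_{l-1}$. Open edges still join equal colours. No edge within $D$ or within $\Lambda_{jh}(x)$ has changed. The new configuration therefore lies in $\mathcal S_j$ and in the same atom of $\F_j$.

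We have changed at most $dh$ colours and $2d^2h$ edges, so the new weight is at least $\min\{p,1-p\}^{2d^2h}$ times the old one. The old configuration can be recovered from the path and the old values, so the map is at most $(2d+1)^{dh}q^{dh}2^{2d^2h}$-to-one. Thus, with $\kappa=e^{-Ah}$ for a suitable $A$,
\[
\P(\mathcal S_j\mid\F_j)\geq\kappa\,\P(\mathcal O_j\mid\F_j).
\]
Consequently $\one_{\mathcal S_j^c}(1+\kappa\one_{\mathcal O_j})$ has conditional expectation at most $1$ given $\F_j$. The product of these variables over $j$ has expectation at most $1$, and it is at least $(1+\kappa)^{J/q}$ on $\mathcal T_x$.
\end{proof}

We now choose the constants of the coarse graining, in the following order:
\[
\delta_0=\frac\vartheta5,\qquad \gamma=\frac{c_{\delta_0}}{2\beta},\qquad \delta=\min\Big\{\frac{\vartheta}{4\cdot3^d},\ \frac{\gamma}{300d}\Big\},\qquad M=\frac{3^d\,(2d\beta5^{d-1}+1)}{c_\delta}.
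\]
Let $\varrho$ be given by Lemma \ref{lem window} for $M'=4dM$, $a=3^{-d}\vartheta/4$ and this $\delta$. Fix an integer
\begin{equation}\label{eq n}
n\geq\frac{d+M}{\delta\varrho^d}.
\end{equation}
The last parameter is a large integer $k$, which determines
\[
m=nk,\qquad h=(n+2)m,\qquad L=m\lceil e^{2Ah}\rceil,\qquad J=\lfloor L/h\rfloor .
\]
We take $k$ so large that every set with $\vartheta k^d$ points has diameter at least $(3m)^{1/d}$.

A $k$-cell $Q$ is \emph{good} if $Q$ and $Q^+$ are both $\delta$-pure, and \emph{bad} otherwise. The \emph{owner} of a good cell $Q$ is the cluster containing $D(Q)$. Adjacent good cells $Q,Q'$ have the same owner: since $\vartheta k^d>\delta(3k)^d$, both $D(Q)$ and $D(Q')$ lie in $D(Q^+)$.

For $u\in\Z^d$, let $B_u$ be the $L$-cell with index $u$, and put
\[
B^j_u=\bigcup_{\|v-u\|\leq j}B_v,\qquad W_u=B_u^3 .
\]

\begin{definition}
Suppose that $W_u\subset\Lambda$. We call $u$ \emph{regular} if the following conditions hold.
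\begin{enumerate}[label=(\alph*)]
\item For every $m$-cell $X\subset B^2_u$, the cube $X^+$ contains at most $Mn^{d-1}$ bad $k$-cells.
\item Every cube in $W_u$ which is made of $n^d$ $m$-cells contains a $\delta$-pure $m$-cell.
\item Every cube $\Delta\subset W_u$ of side $s\in[\varrho m/2,3m]$ with $\min_iN_i(\Delta)\leq\gamma s^{d-1}$ is $\delta_0$-pure. Here $N_i$ is computed with $W_u$ in place of $\Lambda$.
\item The event $\mathcal T_x$ does not occur for any $x\in B^1_u$.
\end{enumerate}
\end{definition}

Regularity depends only on the colours in $W_u\cup\partial W_u$ and the edges in $\E(W_u)$.

\begin{lemma}\label{lem regular}
We have $\sup_\eta\P^\eta_{W_u}(u\text{ is not regular})\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Suppose that (a) fails for $X$. Sorting the bad cells by their index modulo $3$, we find at least $3^{-d}Mn^{d-1}$ disjoint cubes of the form $Q$ or $Q^+$ which are not $\delta$-pure. They lie in the cube of side $5m$ concentric with $X$, and there are at most $3^{(3n)^d}$ such families. By \eqref{eq many} and the choice of $M$, this has probability at most $3^{(3n)^d}e^{-m^{d-1}}$.

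For a given cube, (b) fails with probability at most
\[
\exp\big((2d\beta-c_\delta n)(nm)^{d-1}\big)\leq e^{-m^{d-1}},
\]
by \eqref{eq many} and $n\geq M$. For given $\Delta$ and $i$, condition (c) fails with probability at most $\exp(-c_{\delta_0}s^{d-1}/2)$, by \eqref{eq transfer}, Theorem \ref{thm pisztora} and the choice of $\gamma$. Together with Lemma \ref{lem thread}, this gives
\[
\P^\eta_{W_u}(u\text{ is not regular})\leq CmL^de^{-cm^{d-1}}+(3L)^d(1+e^{-Ah})^{-J/q},
\]
with $C,c$ independent of $k$ and $\eta$. Since $\log L=O(m)$ and $d\geq3$, the first term tends to zero. So does the second, since $e^{-Ah}J\geq e^{Ah}/(2n+4)$ for large $k$.
\end{proof}

The next lemma is deterministic, and it is the central step of the proof.

\begin{lemma}\label{lem recolour}
Let $W_u\subset\Lambda$. Let $S$ be a floating cluster with $\diam S>2L$ which meets $B_u^1$ but not $B_u$. Then there is a colour $i$ such that $u$ is not regular once $S$ has been given the colour $i$.
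\end{lemma}

\begin{proof}
Conditions (a) and (b) depend only on $\omega$, so we may assume that they hold. We say that $S$ is \emph{thick} in an $m$-cell $X$ if $|S\cap X|\geq\vartheta m^d/2$.

\smallskip
\emph{Case 1: $S$ is not thick in any $m$-cell of $B_u^2$.} Choose $x\in S\cap B^1_u$. Since $S\not\subset\Lambda_L(x)$, all the boxes $Z_0,\dots,Z_{J-1}$ are non-empty. They lie in $B^2_u$, and by (b) each of them contains an anchor. No anchor in these boxes belongs to $S$, since $S$ would be thick in its cell. Choose one anchor in each box, and let $i$ be a colour shared by at least $J/q$ of them. Giving $S$ the colour $i$ changes neither the boxes nor the colours of the anchors. Afterwards $\mathcal T_x$ occurs, and (d) fails.

\smallskip
\emph{Case 2: $S$ is thick in some $m$-cell of $B^2_u$.} As $S$ misses $B_u$, there are adjacent $m$-cells $X,X'\subset B_u^2$ such that $S$ is thick in $X$ but not in $X'$. We identify lattice sets with unions of unit cubes and partition $X^+$ as follows. The set $E_0$ consists of the good $k$-cells owned by $S$. For $1\leq j\leq q$, the set $E_j$ consists of the good $k$-cells whose owner is different from $S$ and has colour $j$. The bad cells are added to $E_1$. By (a) and \eqref{eq n}, their volume is at most $Mm^d/n\leq\delta m^d$.

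Applying \eqref{eq others} to the good cells not owned by $S$, we obtain
\[
\tfrac12\vartheta m^d\leq|S\cap X|\leq|E_0\cap X|+3\delta m^d,
\]
so that $|E_0|\geq\vartheta m^d/4$. On the other hand, $\vartheta|E_0\cap X'|\leq|S\cap X'|<\vartheta m^d/2$, so that $|X^+\setminus E_0|\geq m^d/2$. Every face between two different sets $E_j$ belongs to a bad cell. After rescaling $X^+$ to the unit cube, the relative perimeters therefore have sum at most $4dM$.

Lemma \ref{lem window} now gives a colour $i$ and a cube in $X^+$ of side at least $3\varrho m$. Shortening its side by at most $2k$, we obtain a cube $R$ of side $r\in[\varrho m,3m]$ which is made of $k$-cells. This removes at most the fraction $d/(\varrho n)$ of the volume, and the bad cells fill at most the fraction $M/(\varrho^dn)$ of $R$. By \eqref{eq n}, each of the following two families of good cells has volume at least $(\frac12-2\delta)r^d$ in $R$:
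\begin{itemize}
\item[--] the cells owned by $S$;
\item[--] the cells owned by other clusters of colour $i$.
\end{itemize}

Give $S$ the colour $i$. Let $Y$ be the set of vertices of $R$ which are connected to $\partial W_u$ and have a colour different from $i$. In a cell $Q$ of either family, $D(Q)$ has colour $i$, so $|Y\cap Q|\leq2\delta k^d$ by \eqref{eq others}. The remaining cells have volume at most $4\delta r^d$. Hence $|Y|\leq6\delta r^d$.

Consider the cubes obtained from $R$ by removing $t$ layers on every side, where $1\leq t\leq r/(20d)$. Their outer boundaries are disjoint subsets of $R$. One of them, a cube $\Delta$ of side $s\geq(1-\frac1{10d})r$, therefore satisfies
\[
N_i(\Delta)=|Y\cap\partial\Delta|\leq240\,d\,\delta\,r^{d-1}\leq300\,d\,\delta\,s^{d-1}\leq\gamma s^{d-1}.
\]
By \eqref{eq n} we have $k\leq r/(20d)$. The $k$-cells contained in $\Delta$ thus have volume at least $(1-\frac1{5d})^dr^d\geq\frac45r^d$, and those in either family have volume at least $r^d/4$. For each family, the sets $D(Q)$ of these cells contain at least $\vartheta r^d/4>\delta_0s^d$ vertices, all of which lie in $\Delta$-clusters of diameter at least $s^{1/d}$. The vertices from the first family are in $S$ and those from the second are not, so no $\Delta$-cluster contains vertices of both kinds. Hence $\Delta$ is not $\delta_0$-pure, and (c) fails.
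\end{proof}

Choose $\eps_0\in(0,1)$ with
\begin{equation}\label{eq eps}
2\,\eps_0^{1/(2q8^d)}\leq e^{-3d-1},
\end{equation}
and fix $k$ so that the supremum in Lemma \ref{lem regular} is at most $\eps_0$. From now on, $L$ is a constant depending only on $d,q,\beta$.

It remains to deal with the blocks near $\partial\Lambda$. Call $u$ \emph{marginal} if $W_u\not\subset\Lambda$, and let $H_x$ be the number of marginal $u$ for which $W_u$ meets $C_x$.

\begin{lemma}\label{lem marginal}
There are $C,c>0$, independent of $\Lambda,\eta,x$, with $\P^\eta_\Lambda(C_x\text{ floats},\ H_x\geq t)\leq Ce^{-ct}$.
\end{lemma}

\begin{proof}
Fix a residue class of $\Z^d$ modulo $8$. Consider the sets $U_u=W_u\cap\Lambda$ for the marginal $u$ in this class with $x\notin W_u$. At most one $u$ in the class is excluded by the last condition. It suffices to bound the probability that $C_x$ floats and meets at least $t$ of these sets.

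Reveal all colours outside the sets $U_u$ and all edges which do not touch them. Then repeat the following step, making all choices by fixed rules which use only the revealed edges. Choose an edge $yz$ such that $y$ is known to be connected to $x$ and $z$ lies in an unrevealed set $U_u$. Choose a lattice path in $W_u$ from $z$ to $W_u\setminus\Lambda$, stopped at its first vertex $z'\notin\Lambda$. Call $\eta_{z'}$ the \emph{offer} of this step, and reveal the colours in $U_u$ and the edges in $\E(U_u)$. Stop when $x$ is known to be connected to $\partial\Lambda$, or when there is no such edge $yz$.

If $C_x$ floats, then every $U_u$ which it meets is revealed. If an offer equals $\sigma_x$, then by (M) and (F) the edge $yz$ and the chosen path are open with conditional probability at least a constant $\kappa>0$. In that case $C_x$ does not float. The probability that $C_x$ floats and at least $t/q$ offers equal $\sigma_x$ is therefore at most $(1-\kappa)^{t/q}$.

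The offers depend only on $\omega$. If $C_x$ floats and there are at least $t$ offers, give $C_x$ the most frequent one as its colour. By \eqref{eq recolour}, this event has probability at most $q(1-\kappa)^{t/q}$.
\end{proof}

We conclude with a Peierls argument as in \cite{KZ}.

\begin{theorem}\label{thm floating}
There are $C,c>0$ such that $\P^\eta_\Lambda(C_x\text{ floats},\ \Phi(C_x)\geq t)\leq Ce^{-ct}$ for all $\Lambda,\eta,x,t$.
\end{theorem}

\begin{proof}
We may assume that $t>(2L+1)^d$, so that $\diam C_x>2L$ on the event in question. The set $\widehat C=\{u:B_u\cap C_x\neq\emptyset\}$ is finite and connected. Let $\Gamma$ consist of the points outside $\widehat C$ which are at distance $1$ from $\widehat C$ and can be joined to infinity by a lattice path avoiding $\widehat C$. The set $\Gamma$ is connected in the graph in which points at distance $1$ are adjacent, see \cite[Lemma 2.23]{Kes} or \cite{Tim}.

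Every coordinate half-line starting in $\widehat C$ meets $\Gamma$. So the projection of $\Gamma$ to any coordinate hyperplane contains that of $\widehat C$. With the Loomis--Whitney inequality we obtain
\[
|\Gamma|\geq\max\big\{|\widehat C|^{(d-1)/d},\ \diam\widehat C+1\big\}\geq L^{1-d}\,t .
\]
If $x\in B_{u_0}$, then $\Gamma$ meets the line $u_0+\Z e_1$ on both sides of $u_0$, and hence within distance $|\Gamma|$ of $u_0$. There are thus at most $g\,3^{2dg}\leq e^{3dg}$ possibilities for $\Gamma$ with $|\Gamma|=g$.

For every $u\in\Gamma$, the cluster $C_x$ meets $B^1_u$ but not $B_u$. If at least half of the points of $\Gamma$ are marginal, then $H_x\geq L^{1-d}t/2$, and Lemma \ref{lem marginal} applies. Otherwise, Lemma \ref{lem recolour} and the pigeonhole principle provide one colour for $C_x$ which makes at least $|\Gamma|/(2q)$ non-marginal points of $\Gamma$ irregular. At least $|\Gamma|/(2q8^d)$ of them lie in one residue class modulo $8$, and (M) applies to their sets $W_u$.

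For a fixed set of $g$ points, the existence of so many irregular points in one class has probability at most $2^g\eps_0^{g/(2q8^d)}\leq e^{-(3d+1)g}$, by \eqref{eq eps}. By \eqref{eq recolour}, the second alternative has probability at most $q\sum_{g\geq L^{1-d}t}e^{-g}$.
\end{proof}

\subsection{The Density Estimate}\label{sec density}

A cluster with a small cross-section can be cut at a small cost. The part which has been cut off floats, so Theorem \ref{thm floating} applies to it.

\begin{theorem}\label{thm density}
There are $C,c,c_*>0$ such that for all $\eta$ and all $\Lambda\supset\Lambda_r(x)$,
\[
\P^\eta_\Lambda\big(C_x\not\subset\Lambda_r(x),\ |C_x\cap\Lambda_r(x)|<c_*|\Lambda_r(x)|\big)\leq Ce^{-cr}.
\]
\end{theorem}

\begin{proof}
For integers $t\leq r$, let $S_t$ be the $\Lambda_t(x)$-cluster of $x$, and put $V_t=|S_t|$. Let $a_t$ be the number of vertices of $S_t$ at distance $t$ from $x$. Then $V_t-V_{t-1}\geq a_t$.

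At most $d\,a_t$ edges join $S_t$ to the complement of $\Lambda_t(x)$. If they are all closed, then $C_x=S_t$ floats. Let $C,c$ be as in Theorem \ref{thm floating}, and put $\lambda=c/(2d\beta)$. By (B), for every integer $v\geq1$,
\[
\P\big(\Phi(S_t)\geq v,\ a_t\leq\lambda v\big)\leq e^{\beta d\lambda v}\,\P\big(C_x\text{ floats},\ \Phi(C_x)\geq v\big)\leq Ce^{-cv/2}.
\]
The union of these events over $r/2<t\leq r$ and $v\geq t$ has exponentially small probability in $r$.

Suppose that none of them occurs and that $C_x\not\subset\Lambda_r(x)$. Then $\Phi(S_t)\geq t$ for all $t\leq r$. Taking $v=\lfloor\Phi(S_t)\rfloor$, we get $a_t\geq\frac\lambda2V_t^{(d-1)/d}$ for $r/2<t\leq r$. By concavity,
\[
V_t^{1/d}-V_{t-1}^{1/d}\geq\frac{V_t-V_{t-1}}{d\,V_t^{(d-1)/d}}\geq\frac{\lambda}{2d}.
\]
Summation gives $V_r\geq(\lambda r/(4d))^d$, and we may take $c_*=(\lambda/(12d))^d$.
\end{proof}

\subsection{Hausdorff Convergence}\label{sec hausdorff}

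In this section we assume (H2) and use the notation for the scaling limit from the introduction. Let $\kappa^j_N(y)$ be the fraction of the vertices of $\Lambda_f(\lfloor Ny\rfloor)$ which belong to $\K^j_N$. These fractions determine the colour frequencies, also on an interface.

\begin{lemma}\label{lem frequencies}
Almost surely, and locally uniformly in $\Omega$,
\[
\rho^j_N-\kappa^j_N\to\frac{1-\theta}q\quad\text{for all }j,\qquad\qquad\sum_j\kappa^j_N\to\theta .
\]
\end{lemma}

\begin{proof}
Let $s=\lceil K(\log N)^{1/(d-1)}\rceil$. If the constant $K$ is large, then by Theorem \ref{thm floating} and the Borel--Cantelli lemma, almost surely no floating cluster has $\vartheta s^d$ or more vertices when $N$ is large.

Fix $\tau\in(0,\vartheta)$ and a compact subset of $\Omega$. Let $\Delta$ be one of the $O(N^d)$ cubes $\Lambda_f(\lfloor Ny\rfloor)$ with $y$ in this subset, and let $w=2f+1$ be its side. Place $l^d$ disjoint cubes of side $s$ in $\Delta$, where $l=\lfloor w/s\rfloor$. By \eqref{eq scale}, $l\to\infty$. By \eqref{eq many}, the probability that at least $\tau l^d$ of them are not $\tau$-pure is at most
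\[
2^{l^d}\exp\big(2d\beta w^{d-1}-c_\tau\tau\,l^ds^{d-1}\big)\leq e^{-w^{d-1}}
\]
for large $N$. This is smaller than any power of $N$, so almost surely it does not happen for any $\Delta$ when $N$ is large.

Call a cluster small if its diameter is less than $s^{1/d}$. Small clusters which meet $\Delta$ float. In a $\tau$-pure cube $Q$ of side $s$, the set $D(Q)$ lies in $\bigcup_j\K^j_N$. By \eqref{eq others}, all but $2\tau s^d$ of the other vertices of $Q$ lie in small clusters. Hence $\bigcup_j\K^j_N$ fills the fraction $\theta+O(\tau)$ of $\Delta$, and the small clusters fill the fraction $1-\theta+O(\tau)$.

A small cluster has at most $2^ds$ vertices. Consider the number of vertices of $\Delta$ which lie in small clusters of colour $j$. By (R) and Hoeffding's inequality, it differs from its conditional mean given $\omega$ by more than $\tau w^d$ with probability at most $2\exp(-2^{1-d}\tau^2w^d/s)$. Since $w\geq s$, this too is smaller than any power of $N$. We conclude by the Borel--Cantelli lemma and by letting $\tau\to0$ along a sequence.
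\end{proof}

\begin{theorem}\label{thm hausdorff}
Almost surely, the following holds along every subsequence on which $\rho_N$ converges weakly to some $\m_E$.
\begin{enumerate}
\item $N^{-1}\K^j_N\to F_j$ in the Hausdorff sense in $\Omega$.
\item $\rho^j_N\to(1-\theta)/q$ locally uniformly on $\Omega\setminus F_j$, and $\rho_N\to\m_i$ locally uniformly on $F_i\setminus\Sigma$.
\item $I_N^\eps\to\Sigma$ in the Hausdorff sense in $\Omega$ for $0<\eps<\theta/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm density} and the Borel--Cantelli lemma, almost surely for large $N$,
\begin{equation}\label{eq as density}
|\K^j_N\cap\Lambda_r(x)|\geq c_*|\Lambda_r(x)|\qquad\text{whenever }x\in\K^j_N,\quad r\geq(\log N)^2,\quad\Lambda_r(x)\subset\Lambda_N .
\end{equation}
Fix an outcome for which this and Lemma \ref{lem frequencies} hold. Along the subsequence, $\kappa^j_N$ converges weakly to $\theta\one_{E_j}$. Since $f/N\to0$, it follows that
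\begin{equation}\label{eq vague}
N^{-d}\sum_{x\in\K^j_N}\delta_{x/N}\to\theta\one_{E_j}\,dy\qquad\text{vaguely in }\Omega.
\end{equation}

If $y\in F_j$, then \eqref{eq vague} implies $\dist(y,N^{-1}\K^j_N)\to0$. Conversely, suppose that $x_N\in\K^j_N$ and $x_N/N\to y\in\Omega$ along a further subsequence. Then \eqref{eq as density} and \eqref{eq vague} give
\[
\theta\,\big|E_j\cap(y+[-t,t]^d)\big|\geq c_*(2t)^d
\]
for all small $t>0$, so that $y\in F_j$. This proves (1).

By (1), the function $\kappa^j_N$ vanishes on any given compact subset of $\Omega\setminus F_j$ for large $N$. Since $F_i\setminus\Sigma=\Omega\setminus\bigcup_{j\neq i}F_j$, both statements in (2) follow from Lemma \ref{lem frequencies}.

By (2), every point of $\Omega\setminus\Sigma$ has a neighbourhood which eventually misses $I^\eps_N$. Now let $U\Subset\Omega$ be an open cube which misses $I^\eps_N$ for infinitely many $N$. The colour frequencies change by $O(1/f)$ when the centre of the averaging cube moves by one lattice step, while $\|\m_i-\m_j\|=\theta>2\eps$ for $i\neq j$. Hence there is one $i$ such that $\|\rho_N-\m_i\|<\eps$ throughout $U$ for infinitely many $N$. In the weak limit, $\|\m_E-\m_i\|\leq\eps$ almost everywhere in $U$. So $U\subset E_i$ up to a null set, and $U\cap\Sigma=\emptyset$. This proves (3).
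\end{proof}

\section{Applications}\label{sec applications}

\subsection{Convergence to Soap Films}

Assume (H2). Let $\Omega$ be a bounded connected Lipschitz domain. Let $\Gamma_0,\dots,\Gamma_q$ be disjoint relatively open subsets of $\partial\Omega$ which cover it up to an $\H^{d-1}$-null set. Discretise these sets as in \cite{CP01}, impose the colour $j$ on $\Gamma_j$ for $j\geq1$, and leave $\Gamma_0$ free. With the surface tension $\tau_\beta$ of the model, the energy of a partition is
\[
\mathcal I(E)=\sum_{i<j}\int_{\partial^*E_i\cap\partial^*E_j\cap\Omega}\tau_\beta(\nu)\,d\H^{d-1}+\sum_{i\neq j}\int_{\partial^*E_i\cap\Gamma_j}\tau_\beta(\nu)\,d\H^{d-1},
\]
where $\nu$ is the unit normal and $1\leq i,j\leq q$.

Cerf and Pisztora assign a mesoscopic block to the phase $i$ if its colour frequencies agree with $\m_i$ up to an arbitrarily small fixed tolerance. They prove that the resulting partition satisfies a large deviation principle in $L^1$, with speed $N^{d-1}$ and good rate function $\mathcal I-\min\mathcal I$ \cite{CP01}. In particular, the set of minimisers is compact. Apply the Borel--Cantelli lemma and let the tolerance tend to zero. It follows that almost surely every subsequence has a further subsequence along which $\rho_N$ converges weakly to $\m_E$ for a minimiser $E$.

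Conditioning on the colours along the free part of the boundary produces a random boundary condition, so Theorem \ref{thm hausdorff} applies.

\begin{corollary}\label{cor films}
In this setting, almost surely every subsequence has a further subsequence along which, for some minimiser $E$ of $\mathcal I$, the transition layers $I^\eps_N$ converge to the film $\Sigma$ in the Hausdorff sense in $\Omega$, and $\rho_N\to\m_i$ locally uniformly on $F_i\setminus\Sigma$ for every $i$. If the minimiser is unique, the whole sequence converges.
\end{corollary}

\subsection{Absence of Wetting by a Third Phase}

At a discontinuous transition, a layer of the disordered phase can appear between two ordered phases; see \cite{DGO} for the planar Potts model. In our range of temperatures, no layer of a third ordered phase appears, whatever the shape of the domain and of the interface.

\begin{corollary}
Suppose that $\eta$ does not use the colour $j$. With probability at least $1-C/|\Lambda|$, every cluster of colour $j$ has diameter at most $C\log|\Lambda|$ and at most $C(\log|\Lambda|)^{d/(d-1)}$ vertices. If \emph{(H2)} holds and the boundary conditions on the sets $\Lambda_N$ do not use $j$, then almost surely $\rho^j_N\to(1-\theta)/q$ locally uniformly in all of $\Omega$.
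\end{corollary}

\begin{proof}
All clusters of colour $j$ float. The first statement follows from Theorem \ref{thm floating} and a union bound. The second is Lemma \ref{lem frequencies} with $\kappa^j_N=0$.
\end{proof}

\subsection{Rigidity of the Pure Phases}

Let $\mu$ be a Gibbs state of the Potts model on $\Z^d$. Its Edwards--Sokal coupling $\P$ is obtained by opening every edge with equal colours at its endpoints independently with probability $p$. For finite $\Lambda$, the conditional law given the colours outside $\Lambda$ and the edges outside $\E(\Lambda)$ is $\P^\sigma_\Lambda$. Letting $\Lambda\uparrow\Z^d$ in (R), we see that given $\omega$, the finite clusters have independent uniform colours.

The pure phase $\mu^i$ is obtained from $\phi^1$ by giving the colour $i$ to the infinite cluster and independent uniform colours to the others \cite[Theorem 4.91]{Gri}. We use the normalisation $\|\mu-\mu^i\|_{\mathrm{TV}}=\sup_\A|\mu(\A)-\mu^i(\A)|$.

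\begin{theorem}\label{thm gibbs}
Almost surely under $\P$, every infinite cluster $S$ satisfies
\[
\liminf_{r\to\infty}\frac{|S\cap\Lambda_r(0)|}{|\Lambda_r(0)|}\geq c_* .
\]
If \emph{(H2)} holds, then the inequality in part \emph{(6)} of the Main Theorem holds for every colour $i$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm density} with $\Lambda=\Lambda_r(x)$, and use the Borel--Cantelli lemma for each $x$. This proves the first statement, because the lower density does not depend on the centre of the cubes.

Assume (H2). Let $\K'$ be the union of the infinite clusters whose colour is not $i$, and put $\alpha=\P(\K'\neq\emptyset)$. Under $\P^\eta_\Lambda$, the law of $\omega$ is the wired measure conditioned on a decreasing event. The FKG inequality therefore gives $\P(|C_x|=\infty)\leq\theta$, and so
\[
\mu(\sigma_x=i)=\frac1q+\Big(1-\frac1q\Big)\P(|C_x|=\infty)-\P(x\in\K')\leq\mu^i(\sigma_0=i)-\P(x\in\K').
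\]
Average over $x\in\Lambda_r(0)$. By the first statement and Fatou's lemma, the right-hand side of the inequality in (6) is at least $c_*\alpha$.

It remains to show that $\|\mu-\mu^i\|_{\mathrm{TV}}\leq\alpha$, and we may assume that $\alpha<1$. The event $\{\K'=\emptyset\}$ is determined by the configuration outside any finite set. Hence $\P'=\P(\,\cdot\mid\K'=\emptyset)$ has the same conditional laws $\P^\sigma_\Lambda$ as $\P$. Fix a cube $\Delta$. As $\Lambda\uparrow\Z^d$, we have $\P'(N_i(\Delta)=0)\to1$. Inequality \eqref{eq transfer} with $a=0$ yields
\[
\P'(\A)\leq\sup_\xi\phi^\xi_\Delta(\A)
\]
for every event $\A$ which depends only on $\omega|_\Delta$. Apply this to an increasing local event and to its complement, and let $\Delta\uparrow\Z^d$. By monotonicity in $\xi$, we obtain $\phi^0(\A)\leq\P'(\A)\leq\phi^1(\A)$. So $\omega$ has law $\phi^0=\phi^1$ under $\P'$.

Under $\P'$ the infinite cluster has colour $i$, and the finite clusters have independent uniform colours. The colour marginal of $\P'$ is therefore $\mu^i$. Thus $\mu\geq(1-\alpha)\mu^i$, which gives the claim.
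\end{proof}

In particular, no Gibbs state has an infinite cluster confined to a slab, or to any other set of density zero. For the Ising model with spins $\pm1$, the theorem takes the following form.

\begin{corollary}
Let $d\geq3$ and $\beta>\beta_c$, and let $m^*$ be the spontaneous magnetisation of the Ising model. For a Gibbs state $\mu$, put
\[
\overline m(\mu)=\limsup_{r\to\infty}\frac{1}{|\Lambda_r(0)|}\sum_{x\in\Lambda_r(0)}\mu(\sigma_x).
\]
If $\overline m(\mu)=m^*$, then $\mu$ is the plus state. Every other extremal Gibbs state satisfies $\overline m(\mu)\leq m^*-2c_*$.
\end{corollary}

\begin{proof}
Use $\mu(\sigma_x)=2\mu(\sigma_x=+1)-1$ and the fact that distinct extremal Gibbs states are mutually singular.
\end{proof}

\section{Examples on Optimality}\label{sec examples}

The first example shows that the tail bounds have the correct order for every boundary condition.

\begin{example}
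Let $S\subset\Lambda$ be a straight segment of length $t\geq 1$ starting at $x$. By (M) and (F), applied to the set $S$, we have $\P^\eta_\Lambda(C_x=S)\geq e^{-Ct}$. So the decay in the diameter in Theorem \ref{thm floating} is not faster than exponential. Taking $t=r+1$ shows the same for Theorem \ref{thm density}.

Next, let $\Delta\subset\Lambda$ be a cube of large side $s$. All edges between $\Delta$ and $\partial\Delta$ are closed with probability at least $\exp(-2d\beta s^{d-1})$. Given this event, $\omega|_\Delta$ has the free random-cluster law. By Theorem \ref{thm pisztora}, it has a cluster of at least $\vartheta s^d$ vertices with probability at least $1/2$, and this cluster floats. The exponent $(d-1)/d$ in the definition of $\Phi$ is therefore optimal.
\end{example}

The second example shows that uniform convergence fails below the scale $(\log N)^{1/(d-1)}$.

\begin{example}
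Assume (H2), and suppose that $f\to\infty$ but $f^{d-1}/\log N\to0$. Fix an open set $U\Subset\Omega$, a colour $j$ and $\eps>0$. For large $N$, the set $NU$ contains $N$ cubes of side $w=2f+1$ with no edges between them.

Suppose that all edges leaving one of these cubes $\Delta$ are closed. By Theorem \ref{thm pisztora}, (R) and Hoeffding's inequality, the colour frequencies in $\Delta$ are within $\eps$ of $\m_j$ with conditional probability at least $1/(2q)$ for large $N$: up to an event of vanishing probability, it suffices that $D(\Delta)$ receives the colour $j$. By (M), the probability that none of the cubes has such frequencies is at most
\[
\Big(1-\frac1{2q}\,e^{-2d\beta w^{d-1}}\Big)^N\leq\exp\big(-N^{1-o(1)}\big).
\]
Almost surely, $\rho_N$ therefore comes within $\eps$ of every $\m_j$ somewhere in $U$ for all large $N$, even under a constant boundary condition.
\end{example}

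Finally, the number of infinite clusters cannot be bounded by one.

\begin{example}
At low temperature, the three-dimensional Ising model has Gibbs states which are not translation invariant \cite{Dob}. It therefore has an extremal state which is not a pure phase. Such a state is at total variation distance $1$ from both pure phases, so the proof of Theorem \ref{thm gibbs} gives $\alpha=1$ for both colours. Almost surely it has infinite clusters of both colours, each of lower density at least $c_*$.
\end{example}

\end{document}
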